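# Layering and Roughening in a Class of Integer-Valued Interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $h:\mathbb Z^2\to\{0,1,2,\dots\}$ be a random surface with energy $\sum W(h_x-h_y)+\lambda\sum h_x$, where $W$ belongs to a class containing the solid-on-solid and discrete Gaussian models. As $\lambda\downarrow0$, the film under the surface is expected to grow through infinitely many first-order layering transitions below the roughening temperature $T_R$, and continuously above it. Layering has so far been proved only at very low temperature.

We prove it in the whole rigid phase: for small $\lambda$ the translation-invariant Gibbs state is unique except along a sequence $\lambda_n\downarrow0$, where the film gains exactly one layer, and the correlation length stays bounded. In the other direction, we prove that there is no first-order transition, for any $\lambda>0$, in the discrete Gaussian model at $T\ge2T_R$ and in the solid-on-solid model at high temperature. For the discrete Gaussian model between two walls we show that the threshold is exactly $T_R$.

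## 1 Introduction

This paper concerns a two-dimensional integer-valued interface that lies above a hard wall and is pushed towards it by a weak field. The physical background follows the definitions. Let $W:\mathbb Z\to[0,\infty)$ be even and convex, with $W(0)=0<W(1)$, and assume that

$$k\mapsto W(k+1)-2W(k)+W(k-1)\quad\text{is non-increasing on }\{0,1,2,\dots\}. \tag{1.1}$$

Then $W(1)|k|\le W(k)\le W(1)k^2$. The main examples are the solid-on-solid (SOS) model, $W(k)=\beta|k|$, and the discrete Gaussian model, $W(k)=\beta k^2$, at temperature $T=1/\beta$.

For a finite $\Lambda\subset\mathbb Z^2$, a boundary condition $\eta\ge0$ and $\lambda>0$, put

$$\mathrm P^\eta_{\Lambda,\lambda}(h)=\frac1{Z^\eta_{\Lambda,\lambda}}\exp\Big\{-\sum_{xy\,\cap\Lambda\ne\emptyset}W(h_x-h_y)-\lambda\sum_{x\in\Lambda}h_x\Big\}. \tag{1.2}$$

Here $h$ takes non-negative integer values and equals $\eta$ outside $\Lambda$, and the first sum runs over nearest-neighbour edges. A *state* is a translation-invariant Gibbs measure $\nu$ for (1.2) with $\nu(h_0^2)<\infty$. Two states are distinguished:

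$$\mu^-_\lambda=\lim_{\Lambda\uparrow\mathbb Z^2}\mathrm P^0_{\Lambda,\lambda},\qquad \mu^+_\lambda=\lim_{\lambda'\uparrow\lambda}\mu^-_{\lambda'} .$$

We write $H^\pm(\lambda)=\mu^\pm_\lambda(h_0)$ for the thickness of the film. The function $H^-$ is non-increasing and right-continuous, with left limit $H^+$. The state is unique if and only if $H^+(\lambda)=H^-(\lambda)$ (see Section 2.1). Otherwise there is a first-order transition at $\lambda$.

Let $\Lambda_r=[-r,r]^2\cap\mathbb Z^2$. Let $\mathrm Q_r$ be the *free* interface in $\Lambda_r$, which has heights in $\mathbb Z$, zero boundary condition, no wall and no field. The interaction $W$ is *rigid* if $\sup_r\mathrm Q_r(h_0^2)<\infty$, and *rough* otherwise. For the discrete Gaussian model there is $\beta_R=1/T_R\in(0,\infty)$ such that $W$ is rigid exactly when $\beta>\beta_R$ [9, 22, 17].

The measure (1.2) describes a film of an unstable phase adsorbed on a wall, with $\lambda$ measuring the distance to phase coexistence. As Hryniv and Velenik [12] recall, such a film can grow in two ways: by a sequence of first-order *layering* transitions, or continuously (*critical prewetting*). They showed that for one-dimensional interfaces the thickness diverges with the universal exponent $1/3$. The scaling limit is now known, also in the planar Ising model [14, 13]. For real-valued interfaces in higher dimensions, see [24].

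For a two-dimensional integer-valued interface both behaviours should occur. Since de Oliveira and Griffiths [21], the roughening temperature has been expected to separate them; see also [15]. Layering was proved for the SOS model by Dinaburg and Mazel [6], Cesi and Martinelli [4], and Lebowitz and Mazel [19], and for the Ising model by Basuev [3]. These proofs rest on expansions and need a very low temperature. We know of no proof, at any temperature, that the film grows continuously. The closest result is that of Mihailescu and Peled [20], who prove uniqueness at all temperatures for the symmetric constraint $|h|\le S$, with $S$ an integer.

### 1.1 Main results

A *circuit* is a nearest-neighbour cycle in $\mathbb Z^2$. A state has *level* $n$ if, almost surely, every finite set is surrounded both by a circuit on which $h\ge n$ and by a circuit on which $h\le n$.

The first theorem shows that layering persists all the way to the roughening transition.

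**Theorem 1.1.** *Suppose that $W$ is rigid. There are constants $n_0,C,c>0$ and a sequence $\lambda_{n_0}>\lambda_{n_0+1}>\cdots$ tending to $0$ such that, for every $n>n_0$:*

1. *For $\lambda_n<\lambda<\lambda_{n-1}$ the state is unique and has level $n$.*
2. *At $\lambda_n$ there is a first-order transition: $\mu^-_{\lambda_n}$ has level $n$ and $\mu^+_{\lambda_n}$ has level $n+1$.*
3. *For all the states in 1 and 2, the mean height differs from the level by a quantity that tends to $0$, uniformly, as $n\to\infty$. In particular $H^+(\lambda_n)-H^-(\lambda_n)\to1$.*
4. *All these states satisfy $0\le\mathrm{Cov}(h_x,h_y)\le Ce^{-c|x-y|}$.*

*If instead $W$ is rough, the variance of $h_0$ under $\mu^\pm_\lambda$ tends to infinity as $\lambda\downarrow0$.*

The last assertion shows that rigidity is necessary for the conclusion. The second theorem establishes the other mode of growth.

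**Theorem 1.2.** *Assume one of the following.*

*(a) $W(k)=\beta k^2$ with $\beta\le\beta_R/2$.*

*(b) $\sup_k|W(k+1)-W(k)|\le\frac18\log2$; for example, the SOS model with $\beta\le\frac18\log 2$.*

*Then the state is unique for every $\lambda>0$. The thickness $H^+=H^-$ is continuous on $(0,\infty)$ and diverges as $\lambda\downarrow0$.*

When the confinement has an up-down symmetry, the factor $2$ in (a) disappears.

**Theorem 1.3.** *Consider the discrete Gaussian model with heights in $\{0,\dots,S\}$, $S$ odd, and no field. If $\beta\le\beta_R$, the Gibbs measure is unique for every such $S$. If $\beta>\beta_R$, it is not unique for any sufficiently large odd $S$.*

**Remark 1.4.** For the discrete Gaussian film, every temperature below $T_R$ is thus reached by all but finitely many layering lines, and no line reaches $2T_R$. We do not exclude first-order transitions in the window $T_R\le T<2T_R$. Nor do we obtain a rate of decay of correlations in Theorem 1.2.

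**Remark 1.5.** The proof of Theorem 1.1 uses no expansion. Its input is Lammers' sharpness theorem for the free interface [17]. We deduce from it that a small tilt has a cost linear in the slope, and we turn parallel level lines into a tilt by successive reflections. Chessboard estimates then give a Peierls bound that is uniform in the height of the film.

Several tools are borrowed. The reflections are Sheffield's cluster swapping [23] and its one-surface version [5]. A relation between level lines and the free energy at a small slope was exploited, for the opposite purpose, in [7]. The use of chessboard estimates for first-order transitions goes back to [25]. In Theorem 1.2, part (a) combines inequalities of Ginibre [11] and of Regev and Stephens-Davidowitz [22]; the latter was applied to height functions in [2]. Part (b) adapts the coin-tossing idea of [16, 18].

## 2 Proof of Theorem 1.1

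Unless indicated otherwise, the constants $C,c>0$ depend only on $W$. We write $\preceq$ for stochastic domination, and $\mu+1$ for the law of $h+1$ under $\mu$. By convexity of $W$, the measures (1.2) satisfy the FKG inequality and increase with $\eta$. This remains true for arbitrary single-site weights.

### 2.1 The size of a jump

We add to the energy in (1.2) an auxiliary term $\theta\sum_{x\in\Lambda}\mathbf 1\{h_x=0\}$, with $\theta\ge0$, and omit $\theta$ from the notation when it vanishes. Let $f(\lambda,\theta)=\lim_r|\Lambda_r|^{-1}\log Z^0_{\Lambda_r,\lambda,\theta}$, a convex function. The following standard facts are checked in Appendix A.

**Lemma 2.1.** *Let $\lambda>0$ and $\theta\ge0$.*

*(a) The measures $\mathrm P^0_{\Lambda,\lambda,\theta}$ increase to a state $\mu^-_{\lambda,\theta}$, which is the smallest Gibbs measure. It is mixing, positively associated and invariant under the lattice symmetries. It is non-increasing and right-continuous in $\lambda$, and non-decreasing in $\theta$.*

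*(b) Every state $\nu$ at $(\lambda,\theta)$ satisfies, for all $\lambda'>0$ and $\theta'\ge0$,*
$$f(\lambda',\theta')\ge f(\lambda,\theta)-(\lambda'-\lambda)\,\nu(h_0)-(\theta'-\theta)\,\nu(h_0=0).$$

*(c) A state at $(\lambda,\theta)$ that has the same value of $\nu(h_0)$, or of $\nu(h_0=0)$, as $\mu^-_{\lambda,\theta}$ is equal to it.*

*(d) If the state at $(\lambda,0)$ is unique, it is the limit of the corresponding measures on the tori $(\mathbb Z/N\mathbb Z)^2$.*

By (b) and (c), the state is unique wherever $f$ is differentiable in $\lambda$. The same holds wherever $\theta>0$ and $f$ is differentiable in $\theta$. By (a) and (b), the left and right derivatives of $f(\cdot,0)$ are $-H^+$ and $-H^-$. So uniqueness is equivalent to $H^+(\lambda)=H^-(\lambda)$, and it fails for at most countably many $\lambda$.

**Lemma 2.2.** *For every $W$ and every $\lambda>0$,*
$$\mu^+_\lambda\preceq\mu^-_\lambda+1. \tag{2.1}$$
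*Moreover, $H^-(\lambda)\to\infty$ as $\lambda\downarrow0$.*

**Proof.** Raising $\theta$ to $\infty$ and the boundary condition from $0$ to $1$ turns $\mathrm P^0_{\Lambda,\lambda,\theta}$ into $\mathrm P^0_{\Lambda,\lambda}+1$. Hence
$$\mu^-_{\lambda,\theta}\preceq\mu^-_\lambda+1 .\tag{2.2}$$
Choose $\theta>0$ at which $f(\lambda,\cdot)$ is differentiable. The decreasing limit of $\mu^-_{\lambda',\theta}$ as $\lambda'\uparrow\lambda$ is a state at $(\lambda,\theta)$, so it equals $\mu^-_{\lambda,\theta}$. This limit dominates $\mu^+_\lambda$, and (2.1) follows.

Lifting all configurations by one unit shows that $f(\lambda,1)\ge f(\lambda,0)-\lambda$. Lemma 2.1(b) then gives $\mu^-_{\lambda,1}(h_0=0)\le\lambda$. Suppose $H^-\le A$ along a sequence $\lambda\to0$. By (2.2), with $\mu^-_{\lambda,1}$-probability at least $1/2$, the four neighbours of the origin have height at most $8(A+1)$. Given such neighbours, the probability of $h_0=0$ is bounded below uniformly in $\lambda$. This is a contradiction. ∎

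### 2.2 Reflections

We treat two situations together. Each has site variables $\varphi_x$, an integer field $\xi$, an edge energy $E$, and maps $R_a$ for $a\in\{0,1\}$.

* *One surface.* Fix $n\in\mathbb Z$. Put $\varphi=h$, $\xi=h-n$, $E(\varphi_x,\varphi_y)=W(h_x-h_y)$ and $R_ah=2(n+a)-h$.
* *Two surfaces.* Put $\varphi=(h^1,h^2)$ and $\xi=h^1-h^2$. Let $E$ be the sum of the two edge energies, and put $R_a(h^1,h^2)=(h^2+a,h^1-a)$.

In both cases $R_a$ is an involution that sends $\xi$ to $2a-\xi$, and $E(R_au,R_av)=E(u,v)$. The composition $R_1R_0$ is the translation by $2$ in the first case and by $(1,-1)$ in the second. Also,

$$E(R_a\varphi_x,\varphi_y)\le E(\varphi_x,\varphi_y)\quad\text{whenever }(\xi_x-a)(\xi_y-a)\le0. \tag{2.3}$$

Indeed, in this case the reflection does not increase $|\xi_x-\xi_y|$. The energy is an even convex function of $\xi_x-\xi_y$; for two surfaces this holds at fixed $h^1+h^2$, which $R_a$ preserves.

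Give each edge $e=xy$ a mark $t_e$, equal to $E(\varphi_x,\varphi_y)$ plus an independent exponential variable of mean one. The edge then has weight $e^{-t_e}\mathbf 1\{t_e\ge E(\varphi_x,\varphi_y)\}\,dt_e$. Call $e$ *$a$-open* if $E(R_a\varphi_x,\varphi_y)>t_e$, and *$a$-closed* otherwise. Given $\varphi$, edges are $a$-open independently, with probabilities

$$1-\exp\big\{-\big(E(R_a\varphi_x,\varphi_y)-E(\varphi_x,\varphi_y)\big)_+\big\}. \tag{2.4}$$

By (2.3), $\xi-a$ has the same strict sign at the two ends of an $a$-open edge. The definitions give the following property.

> **(R)** Suppose all edges leaving a set $B$ are $a$-closed. Applying $R_a$ on $B$, with the marks unchanged, preserves all the edge weights and the set of $a$-open edges.

We write $0\leftrightarrow x$ for connection by $0$-open edges.

We shall also use an elementary inequality. If $X^1,X^2$ are independent, take values in $\{0,1,\dots\}$, and satisfy $X^2\preceq X^1$, then

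$$\mathrm E\,\mathrm{sgn}(X^1-X^2)\ge\big(\mathrm P(X^2=0)-\mathrm P(X^1=0)\big)^2. \tag{2.5}$$

To see this, put $D(j)=\mathrm P(X^1>j)-\mathrm P(X^2>j)\ge0$. The left side equals $\sum_j\mathrm P(X^2=j)\,(D(j)+D(j-1))$, and $\mathrm P(X^2=0)\ge D(0)$.

**Lemma 2.3.** *(a) Suppose $\mu^+_\lambda\ne\mu^-_\lambda$. Under $\mu^+_\lambda\otimes\mu^-_\lambda$, the origin belongs with positive probability to an infinite $0$-open cluster on which $\xi\ge1$.*

*(b) If $\nu$ is a state and $\nu\otimes\nu$ has no infinite $0$-open cluster, then $2\,\mathrm{Cov}_\nu(h_0,h_x)=\mathrm E[\xi_0\xi_x;\,0\leftrightarrow x]$.*

**Proof.** The map $R_0$ exchanges the two surfaces, so it also preserves the wall constraint and the field term. By (R) and the Gibbs property, exchanging the surfaces on the cluster of the origin, when that cluster is finite, preserves the joint law. This proves (b). It also shows that finite clusters contribute nothing to $\mathrm E\,\mathrm{sgn}\,\xi_0$. In (a) this expectation is positive, by (2.5) and Lemma 2.1(c). ∎

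### 2.3 The cost of a tilt

The following is all that we need to know about the free interface.

**Theorem 2.4** (Lammers and Ott [18]; Lammers [17]). *Let $W$ be as in Section 1. If $W$ is rough, the free interface has no translation-invariant Gibbs measure. If $W$ is rigid, $\mathrm Q_r$ converges to a translation-invariant Gibbs measure $\mathrm Q$, and there is $m>0$ such that $\lim_r\mathrm Q_r(h_0h_x)\le e^{-m|x|}$ for all large $|x|$.*

Until the last step of Section 2.5, we assume that $W$ is rigid.

**Lemma 2.5.** *There is $c_0>0$ such that, for all large $j$ and $\ell$ and every horizontal segment $I$ with $\ell$ edges,*
$$q(j):=\mathrm Q(h\ge j\text{ on }I)\le e^{-c_0j\ell}.$$

**Proof.** Let $I$ join $0$ to $x$, and use the one-surface reflection with $n=0$. By (R), $\mathrm Q_r(h_0h_x)\ge\mathrm Q_r(0\leftrightarrow x)$. By (2.4), an edge with both heights at least $J$ is $0$-open with probability at least $1-e^{-2JW(1)}$. Hence
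$$q(J)\,\big(1-e^{-2JW(1)}\big)^\ell\le e^{-m\ell}.$$
By FKG, $q(-J)\ge\mathrm Q(h_0\ge-J)^{\ell+1}$. We can therefore fix $J$ so that $q(J)\le e^{-3m\ell/4}$ and $q(-J)\ge e^{-m\ell/4}$ for all large $\ell$.

Next, $q$ is log-concave. Let $w_b(h)$ be the Gibbs weight in $\Lambda_r$ with constant boundary condition $b$. Convexity of $W$ gives $w_0(h)w_1(h')\le w_0(h\wedge h')w_1(h\vee h')$. If $h\ge j+1$ and $h'\ge j$ on $I$, then $h\wedge h'\ge j$ and $h\vee h'\ge j+1$ on $I$. The four functions theorem [1], followed by $r\to\infty$, yields $q(j+1)q(j-1)\le q(j)^2$.

Extrapolating from the values at $\pm J$ gives $q(j)\le e^{-mj\ell/(4J)}$ for all $j\ge J$. ∎

For a lattice rectangle $D$, let $Z_D$ be the partition function of the free interface with $h=0$ on the sides of $D$. Put
$$f_0=\sup_D\frac{\log Z_D}{\mathrm{area}(D)}\in[0,\infty).$$
Let $Z_N(k)$ be the total weight of the functions $h:\mathbb Z^2\to\mathbb Z$ satisfying
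$$h_0=0,\qquad h_{x+Ne_1}=h_x,\qquad h_{x+Ne_2}=h_x+k,$$
where the energy is that of the $2N^2$ edges of one period.

**Lemma 2.6.** *There is $\tau>0$ such that, for $1\le|k|\le N$,*
$$Z_N(k)\le\exp\{f_0N^2-\tau|k|N+CN\}.$$

**Proof.** Take $\tau=c_0/2$ and, by symmetry, $k\ge1$. Let $w(b)$ be the contribution to $Z_N(k)$ of the functions whose restriction to the sides of $[0,N]^2$ is $b$. We first show that
$$\log w(b)\le f_0N^2-\tau kN. \tag{2.6}$$

For a finite set $F$, bounding the conditional partition function along a spanning forest gives
$$\mathrm Q(h=0\text{ on }F\mid h\text{ off }F)\ge\Big(\sum_je^{-W(j)}\Big)^{-|F|}\exp\Big\{-\sum_{x\in F,\,y\notin F,\,x\sim y}W(h_y)\Big\}.$$
Since $\mathrm Q(h_0^2)<\infty$, Jensen's inequality yields $\mathrm Q(h=0\text{ on }F)\ge e^{-C|F|}$.

Tile $[0,MN]\times[0,M'N]$ by squares of side $N$, and prescribe the values $b+jk$ on the sides of the squares in the $j$-th row, $j=0,\dots,M'-1$. Reflect this picture in the top side $I$ of the tiled region. Surround the result by a frame of zeros at distance one. This frame bounds a rectangle $D$ of area $(MN+2)(2M'N+2)$.

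Below, $C_b$ may depend on $N,k,b$, and $C_{b,M'}$ may also depend on $M'$. The configurations just described have total weight at least $w(b)^{2MM'}\exp\{-C_bM-C_{b,M'}\}$. They all satisfy $h\ge M'k-C_b$ on $I$. By Lemma 2.5 and the Gibbs property, for large $M$ and $M'$,
$$e^{-c_0MN(M'k-C_b)}\ \ge\ e^{-C(M+M')N}\;\frac{w(b)^{2MM'}\,e^{-C_bM-C_{b,M'}}}{e^{f_0\,\mathrm{area}(D)}} .$$
Take logarithms, divide by $2MM'$, and let first $M\to\infty$ and then $M'\to\infty$. This gives (2.6).

It remains to count the boundary data. A configuration is determined by its increments along a spanning tree. So the configurations with energy above $AN^2$ have total weight at most
$$e^{-AN^2/2}\Big(\sum_je^{-W(j)/2}\Big)^{N^2}\le e^{-\tau N^2}$$
for a large constant $A$. Any other configuration has a row and a column of energy at most $AN$ each. After one of $N^2$ translations and the subtraction of a constant, these are the sides of the square. At most $e^{2AN}(\sum_je^{-W(j)})^{2N}$ boundary data $b$ arise in this way. Summing (2.6) over them proves the lemma. ∎

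### 2.4 Contours

A *contour* of $\xi$ is a connected component of the set of dual edges that cross an edge $xy$ with $\xi_x\le0<\xi_y$.

Consider the interface on the torus of side $N$ with a general single-site potential $U:\mathbb Z\to[0,\infty]$, in place of the wall and the field. For two surfaces, take two independent such interfaces, possibly with different potentials. We always assume $\sum_je^{-U(j)}<\infty$.

**Proposition 2.7.** *There are $K,L\in\mathbb N$ and $\delta,C,c>0$, depending only on $W$, with the following property. Suppose that each potential is at most $\delta$ on $\{0,\dots,K\}$. In both situations of Section 2.2, every weak limit point of the torus measures along $N\in6L\mathbb N$ satisfies*
$$\mathrm P\big(\text{the contour through a given dual edge has diameter}\ge r\big)\le Ce^{-cr}. \tag{2.7}$$

The constants do not depend on the level $n$ in the one-surface case. This uniformity is essential below.

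**Proof.** Choose $L$ so large that $z:=10L^2e^{-\tau L/2}\le32^{-12}$, and put $\delta=\tau/(24L)$. Choose a rectangle $D$ and an even $K$ such that the configurations with $|h|\le K/2$ contribute at least $e^{(f_0-\delta)\mathrm{area}(D)}$ to $Z_D$. Tile the torus by copies of $D$, set $h=0$ on what is left over, and add $K/2$ to all heights. This shows that each torus partition function is at least
$$\exp\{(f_0-2\delta)N^2-CN\}. \tag{2.8}$$

*Step 1: parallel contours.* Let $k=N/(3L)$, an even number. Let $\Sigma_i$ be the strip made of the rows $3L(i-1),\dots,3Li$, for $1\le i\le k$. Let $\mathcal E_N$ be the event that each strip contains a closed path of contour edges winding once around the torus. We claim that
$$\mathrm P(\mathcal E_N)\le\exp\{-\tau kN+4\delta N^2+O(N)\}, \tag{2.9}$$
where the error term may depend on the potentials.

Cut the torus along row $0$. This gives a cylinder whose row $N$ repeats row $0$; the horizontal edges of row $N$ are not counted. Since $U\ge0$, dropping the potential at all sites but the origin can only increase the weights. Introduce the marks of Section 2.2.

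Put $a_i=1$ for odd $i$ and $a_i=0$ for even $i$. Let $B_i$ consist of all rows from $3Li$ upwards, together with the sites joined to row $3Li$ by $a_i$-open edges of $\Sigma_i$. When $B_i$ does not meet the bottom row of $\Sigma_i$, let $\Phi_i$ be the map that applies $R_{a_i}$ on $B_i$. By (R), $\Phi_i$ is a weight-preserving involution. It changes nothing in the strips below $\Sigma_i$, nor in row $0$.

By (2.3), every edge crossed by a contour is both $0$-closed and $1$-closed. A winding contour in $\Sigma_i$ separates the top row of the strip from its bottom row. Thus on $\mathcal E_N$ we can apply $\Phi_k$, then $\Phi_{k-1}$, and so on down to $\Phi_1$. The composition is injective and preserves the weight.

In the image, row $N$ is obtained from row $0$ by applying $(R_1R_0)^{k/2}$. This is the translation by $k$ for one surface, and by $(k/2,-k/2)$ for two. The total weight of $\mathcal E_N$ is therefore at most $Z_N(k)$ in the first case and $Z_N(k/2)Z_N(-k/2)$ in the second, times one factor $\sum_je^{-U(j)}$ per surface. Lemma 2.6 and (2.8) give (2.9).

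*Step 2: crossings of rectangles.* The torus measures have nearest-neighbour interactions and are reflection invariant. They are therefore reflection positive with respect to lines of sites, and the chessboard estimate [8] applies.

We recall its statement. Tile the torus by $\mathcal N$ congruent closed rectangles, with an even number in each direction. For an event $A$ in one tile, let $\mathfrak z(A)^{\mathcal N}$ be the probability that $A$ and all its images under successive reflections in the sides of the tiles occur. Then events $A_1,\dots,A_j$ in distinct tiles occur together with probability at most $\prod_i\mathfrak z(A_i)$.

Use tiles of width $L$ and height $3L$. Call a tile *crossed* if a path of contour edges enters it across an edge $e$ of its left side, stays in its interior, and leaves across an edge $e'$ of its right side. Let $A_{e,e'}$ be this event for given $e,e'$. There are $9L^2$ choices of the pair.

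The reflected copies of such a path join into winding paths, one in each strip. Hence, by (2.9),
$$\mathfrak z(A_{e,e'})\le\mathrm P(\mathcal E_N)^{3L^2/N^2}\le e^{-\tau L+12\delta L^2+o(1)}=e^{-\tau L/2+o(1)} .$$
So for large $N$, any $j$ given tiles are all crossed with probability at most $z^j$. The same holds for translated and rotated tilings.

*Step 3: the Peierls sum.* Cover the plane by squares of side $L$. Suppose that the contour through a given dual edge has diameter at least $r\ge10L$. It then visits a self-avoiding chain of $\ell=\lfloor r/(4L)\rfloor$ adjacent squares, starting from a fixed square. There are at most $4^\ell$ such chains.

For each square in the chain, the contour leaves the concentric square of side $3L$. It therefore crosses, in the short direction, one of the four $L\times3L$ or $3L\times L$ rectangles flanking the square. There are $4^\ell$ ways of choosing these rectangles.

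Each rectangle flanks at most two squares, and the rectangles fall into six tilings, according to orientation and offset modulo $3L$. So at least $\ell/12$ distinct crossed rectangles belong to a single tiling. The total probability is at most $16^\ell z^{\ell/12}\le2^{-\ell}$. The event in (2.7) is local, so the bound passes to weak limits. ∎

The next lemma records the geometric consequences of (2.7).

**Lemma 2.8.** *Suppose that the law of $\xi$ satisfies (2.7).*

*(a) Almost surely, exactly one of the sets $\{\xi\ge1\}$ and $\{\xi\le0\}$ contains circuits around every finite set. We say that the* sea *is* high *or* low*, respectively.*

*(b) There is an event $\mathcal S_r^{\rm high}$, depending only on $\xi$ in $\Lambda_{5r}$, that differs from the event that the sea is high by probability at most $Ce^{-cr}$. On $\mathcal S^{\rm high}_r$ there is a circuit in $\Lambda_{2r}\cap\{\xi\ge1\}$ around $\Lambda_r$. There is an analogous event $\mathcal S_r^{\rm low}$.*

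*(c) The probability that the sea is low and that $0$ is joined to $x$ in $\{\xi\ge1\}$ is at most $Ce^{-c|x|}$.*

**Proof.** Let $r\ge10$, and let $\mathcal G_r$ be the event that no contour of diameter at least $r/2$ meets $[-4r,4r]^2$. It fails with probability at most $Ce^{-cr}$.

On $\mathcal G_r$, take the union of $[-r-\frac12,r+\frac12]^2$ and the contours meeting it. Going around this union gives a circuit in $\Lambda_{2r}$ that crosses no contour. It lies entirely in one of the two sets. Still on $\mathcal G_r$, all such circuits in $\Lambda_{4r}$ around $\Lambda_r$ lie in the same set, since otherwise a large contour would separate two of them.

Let $\mathcal S_r^{\rm high}$ and $\mathcal S_r^{\rm low}$ be the two resulting parts of $\mathcal G_r$. On $\bigcap_{j\ge0}\mathcal G_{2^jr}$, the same alternative holds at all scales $2^jr$. This proves (a) and (b).

In (c), the cluster of the origin is finite. It is thus enclosed by a contour of diameter at least $|x|_\infty$. Sum (2.7) over the positions at which this contour meets the positive horizontal axis. ∎

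In particular, among laws satisfying (2.7) with fixed constants, the probability of a high sea is continuous under weak convergence.

### 2.5 The layers

Put $\lambda_0=\delta/K$ and $\mathcal M=\{\mu^\pm_\lambda:0<\lambda<\lambda_0\}$.

At points of uniqueness, Lemma 2.1(d) and Proposition 2.7 give (2.7). The sea is then non-random, because the state is mixing. Every member of $\mathcal M$ is a weak limit of states at points of uniqueness. By the continuity just noted, we obtain the following.

> For $\nu,\nu'\in\mathcal M$ and $n\in\mathbb Z$, the field $h-n$ under $\nu$ and the field $h^1-h^2$ under $\nu\otimes\nu'$ satisfy (2.7) and have a non-random sea.

We also need a bound on gradients. On the torus, the partition function is at least $1$. So the exponential moment of half the gradient energy is at most $(1-e^{-\lambda})^{-1}C^{N^2}$, by the spanning tree bound. The chessboard estimate with unit tiles, followed by the same limits as above, gives
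$$\nu(|h_x-h_y|\ge t)\le Ce^{-ct}\qquad(x\sim y,\ \nu\in\mathcal M). \tag{2.10}$$

*Step 1: levels.* For $\nu\in\mathcal M$, let $p(\nu)$ be the smallest $n$ for which $h-n$ has a low sea. It is non-negative, and it is finite by Lemma 2.8(b). By Lemma 2.8(a), $\nu$ has level $p(\nu)$. The map $p$ is increasing for $\preceq$ and continuous under weak convergence within $\mathcal M$.

With probability at least $1-Ce^{-cr}$, the box $\Lambda_{2r}$ contains a site with $h\le p(\nu)$ and a site with $h\ge p(\nu)$. Together with (2.10), this gives
$$\nu\big(|h_0-p(\nu)|>4r^2\big)\le Ce^{-cr}. \tag{2.11}$$
Thus all moments of $h_0-p(\nu)$ are bounded uniformly on $\mathcal M$.

*Step 2: the transition points.* The function $\lambda\mapsto p(\mu^-_\lambda)$ is integer-valued, non-increasing and right-continuous. Its left limit is $p(\mu^+_\lambda)$. By (2.1), its jumps have size one. By Lemma 2.2 and (2.11), it tends to infinity as $\lambda\downarrow0$. For large $n$, put
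$$\lambda_n=\inf\{\lambda:p(\mu^-_\lambda)\le n\}.$$
These numbers decrease strictly to $0$, and assertion 2 holds. For $\lambda_n<\lambda<\lambda_{n-1}$, both $\mu_\lambda^+$ and $\mu^-_\lambda$ have level $n$.

*Step 3: the mean height.* Let $\nu=\mu^\pm_\lambda$ and $p=p(\nu)$, and fix $r$. Outside an event of probability $Ce^{-cr}$, there is a circuit in $\Lambda_{2r}$ around $\Lambda_r$ on which $h\le p$. Condition on the outermost such circuit and on everything outside it. In its interior $D$, the field is dominated by $\mathrm P^p_{D,\lambda}$.

As $\lambda\downarrow0$ we have $p\to\infty$. So $\mathrm P^p_{D,\lambda}(h_0)-p$ tends to the mean of the free interface in $D$ with zero boundary condition, which is $0$. There are finitely many possible $D$. By (2.11) and the Cauchy–Schwarz inequality,
$$\limsup_{\lambda\downarrow0}\big(\nu(h_0)-p\big)\le Ce^{-cr}.$$
Circuits on which $h\ge p$ give the matching lower bound. Letting $r\to\infty$ proves assertion 3.

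*Step 4: correlations.* Let $\nu\in\mathcal M$. Under $\nu\otimes\nu$, the field $\xi=h^1-h^2$ is symmetric in law. Its sea cannot be high: otherwise both $\{\xi\ge1\}$ and $\{\xi\le-1\}$ would surround every finite set, contrary to Lemma 2.8(a).

So the sea is low. By Lemma 2.8(c) and symmetry, all $0$-open clusters are finite and $\mathrm P(0\leftrightarrow x)\le Ce^{-c|x|}$. Lemma 2.3(b), Hölder's inequality and (2.11) give assertion 4.

*Step 5: uniqueness.* Let $\lambda_n<\lambda<\lambda_{n-1}$. By Step 3, $\varepsilon=H^+(\lambda)-H^-(\lambda)$ tends to $0$ as $n\to\infty$, uniformly in $\lambda$. By a monotone coupling, the marginals of $\mu^+_\lambda$ and $\mu^-_\lambda$ on $\Lambda_{5r}$ are within $|\Lambda_{5r}|\varepsilon$ in total variation. Using Step 4,
$$\mu^+_\lambda\otimes\mu^-_\lambda(\mathcal S^{\rm high}_r)\le\mu^-_\lambda\otimes\mu^-_\lambda(\mathcal S^{\rm high}_r)+|\Lambda_{5r}|\varepsilon\le Ce^{-cr}+|\Lambda_{5r}|\varepsilon .$$
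Fix $r$ large, and then take $n$ large. Since the sea of $\mu^+_\lambda\otimes\mu^-_\lambda$ is non-random, it must be low. Hence $\{\xi\ge1\}$ has no infinite cluster, and $\mu^+_\lambda=\mu^-_\lambda$ by Lemma 2.3(a). This completes the proof of assertion 1.

*Step 6: rough interactions.* Let $W$ be rough, and suppose that the variance of $h_0$ stays bounded along a sequence $\lambda\to0$. Subtract from $h$ the integer part of its mean, which diverges by Lemma 2.2. The resulting laws are tight. Any limit point is a translation-invariant Gibbs measure of the free interface, contradicting Theorem 2.4. ∎

## 3 Proof of Theorem 1.2

By Section 2.1, it is enough to prove that $\mu^+_\lambda=\mu^-_\lambda$ for every $\lambda>0$. Both parts start from (2.1).

### 3.1 The discrete Gaussian model

Write $\mathrm Q_r^\beta$ for the free measure with $W(k)=\beta k^2$, and put $\alpha_r(\beta)=\mathrm Q^\beta_r(h_0=0)$. The law of $h_0$ is symmetric. It is log-concave, by the four functions argument of Lemma 2.5. If $\beta\le\beta_R$, its variance is unbounded in $r$, and therefore
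$$\inf_r\alpha_r(\beta)=0\qquad(\beta\le\beta_R). \tag{3.1}$$

We need two correlation inequalities.

**Lemma 3.1.** *Let $\zeta$ be a field on $\Lambda_r$ with $\zeta_x\in2\mathbb Z+s_x$, where the $s_x$ are non-negative integers. Give it the weight $\exp\{-J\sum(\zeta_x-\zeta_y)^2\}$, $J>0$, and a constant positive boundary condition. Conditioning on $|\zeta_x|\le s_x$ for all $x$ does not increase $\mathrm E\,\mathrm{sgn}\,\zeta_0$.*

**Proof.** This is a ferromagnet with even single-site measures and a non-negative external field. Ginibre's inequality [11] states that $\mathrm{Cov}(F(\zeta_x),G(\zeta_y))\ge0$ in such a system, provided each of $F,G$ is even or odd and is non-negative and non-decreasing on $[0,\infty)$.

Insert the factor $\exp\{-u\sum_x\mathbf 1\{|\zeta_x|>s_x\}\}$, which keeps the single-site measures even. The derivative of $\mathrm E\,\mathrm{sgn}\,\zeta_0$ in $u$ is then non-positive. Let $u$ increase from $0$ to $\infty$. ∎

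**Lemma 3.2.** *Let $v\in\mathbb R^{\Lambda_r}$. Give $g\in\mathbb Z^{\Lambda_r}$ the weight $\exp\{-\beta\sum((g+v)_x-(g+v)_y)^2\}$, with $g+v=0$ outside $\Lambda_r$. Then $\mathrm P(g_0=j)\le\alpha_r(\beta)$ for all $j\in\mathbb Z$.*

**Proof.** For a set $A\subset\mathbb R^{\Lambda_r}$, write $\rho(A)=\sum_{u\in A}e^{-\beta\sum(u_x-u_y)^2}$. For any lattice $\mathbb L$ and any vectors $v,u$, the main inequality of [22] states that
$$\rho(\mathbb L+v)^2\rho(\mathbb L+u)^2\le\rho(\mathbb L)^2\,\rho(\mathbb L+v+u)\,\rho(\mathbb L+v-u).$$
By the inequality of arithmetic and geometric means,
$$2\rho(\mathbb L+v)\rho(\mathbb L+u)\le\rho(\mathbb L)\big(\rho(\mathbb L+v+u)+\rho(\mathbb L+v-u)\big).$$
Take $\mathbb L=\{g\in\mathbb Z^{\Lambda_r}:g_0=0\}$, and sum over the integer multiples $u$ of $\mathbf 1_{\{0\}}$. We get
$$\frac{\rho(\mathbb L+v)}{\rho(\mathbb Z^{\Lambda_r}+v)}\le\frac{\rho(\mathbb L)}{\rho(\mathbb Z^{\Lambda_r})}=\alpha_r(\beta).$$
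This is the case $j=0$. The general case follows on replacing $v$ by $v+j\mathbf 1_{\{0\}}$. ∎

**Proof of Theorem 1.2(a).** Fix any $\eta\ge0$. Let $h^1\sim\mathrm P^{\eta+1}_{\Lambda_r,\lambda}$ and $h^2\sim\mathrm P^\eta_{\Lambda_r,\lambda}$ be independent, and condition on $s=h^1+h^2$.

The field term is then constant. The difference $\xi=h^1-h^2$ has weight $\exp\{-\frac\beta2\sum(\xi_x-\xi_y)^2\}$, boundary condition $1$, and values $\xi_x\in2\mathbb Z+s_x$. The wall constraints for the two surfaces become $|\xi_x|\le s_x$. By Lemma 3.1,
$$\mathrm E[\mathrm{sgn}\,\xi_0\mid s]\le\mathrm E\,\mathrm{sgn}\,\zeta_0,$$
where $\zeta$ is the same field without these constraints.

The law of $\zeta$ is invariant under $\zeta\mapsto2-\zeta$. Hence
$$\mathrm E\,\mathrm{sgn}\,\zeta_0=\mathrm P(\zeta_0>0)-\mathrm P(\zeta_0>2)=\mathrm P(\zeta_0\in\{1,2\}).$$
By parity, this is the probability of a single value. Write $\zeta=1+2(g+v)$, with $g$ integer-valued and $v_x\in\{0,\frac12\}$. Then $g$ is as in Lemma 3.2, at inverse temperature $2\beta$. So $\mathrm E\,\mathrm{sgn}\,\xi_0\le\alpha_r(2\beta)$, and (2.5) gives
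$$\mathrm P^{\eta}_{\Lambda_r,\lambda}(h_0=0)-\mathrm P^{\eta+1}_{\Lambda_r,\lambda}(h_0=0)\le\sqrt{\alpha_r(2\beta)},$$
uniformly in $\eta$ and $\lambda$.

The function $\eta\mapsto\mathrm P^\eta_{\Lambda_r,\lambda}(h_0=0)$ is decreasing. By the Gibbs property and (2.1),
$$\mu^+_\lambda(h_0=0)\ge\int\mathrm P^{\eta+1}_{\Lambda_r,\lambda}(h_0=0)\,d\mu^-_\lambda(\eta)\ge\mu^-_\lambda(h_0=0)-\sqrt{\alpha_r(2\beta)} .$$
If $2\beta\le\beta_R$, then (3.1) shows that the two contact probabilities are equal. Lemma 2.1(c) gives $\mu_\lambda^+=\mu^-_\lambda$. ∎

### 3.2 Lipschitz interactions

We use the theorem of Gandolfi, Keane and Russo [10]. Consider a site percolation on $\mathbb Z^2$ that is positively associated, invariant under translations and axis reflections, and ergodic under each of the two coordinate translations. If it has an infinite occupied cluster, then almost surely every finite set is surrounded by an occupied circuit.

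**Proof of Theorem 1.2(b).** Take two surfaces, put $\xi=h^1-h^2$, and toss an independent fair coin at each site. Colour $x$ *black* if $\xi_x\ge2$, or if $\xi_x=1$ and its coin shows heads. Otherwise colour it white.

First let $(h^1,h^2)$ have law $(\mu^-_\lambda+1)\otimes\mu^-_\lambda$. Then $\xi-1$ is symmetric in law, so the black set and the white set have the same distribution. The black set is increasing in $h^1$, in $-h^2$ and in the coins. By Lemma 2.1(a), it satisfies the hypotheses of [10].

If black percolated, white would percolate too, contradicting the existence of black circuits around every finite set. So black does not percolate. By (2.1), it does not percolate under $\mu^+_\lambda\otimes\mu^-_\lambda$ either.

Now work under $\mu^+_\lambda\otimes\mu^-_\lambda$, and condition on $(h^1,h^2)$ with $\xi_0\ge1$. Replace each edge by two directed edges, and declare these open independently, with the probability (2.4) for $a=0$. The set reachable from the origin has the same law as the $0$-open cluster, because exploring the cluster tests each edge in at most one direction. This set lies in $\{\xi\ge1\}$.

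If $\xi_y=1$, exchanging the surfaces at $y$ changes each height by one. The energy of an edge at $y$ thus changes by at most $\frac14\log2$. The probability that at least one of the four directed edges into $y$ is open is therefore at most $1-e^{-\log2}=\frac12$.

These events are independent for different $y$. We can couple them with the coins so that each of them implies heads. Then every reachable site other than the origin is black, so the cluster is almost surely finite. Lemma 2.3(a) gives $\mu^+_\lambda=\mu^-_\lambda$. ∎

## 4 Proof of Theorem 1.3

Let $\beta\le\beta_R$, and take the boundary condition $S$ on $\Lambda_r$. The field $\zeta=2h-S$ has odd values and satisfies $|\zeta|\le S$. It is of the form treated in Lemma 3.1, with $s_x=S$ and $J=\beta/4$. Without the constraint it equals $S+2g$, where $g\sim\mathrm Q^\beta_r$. Therefore
$$\mathrm E\,\mathrm{sgn}(2h_0-S)\le\mathrm Q^\beta_r(|g_0|<S/2)\le S\,\alpha_r(\beta).$$

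By (3.1), the largest Gibbs measure gives probability at most $\frac12$ to $\{h_0>S/2\}$. By the symmetry $h\mapsto S-h$, the smallest gives it probability at least $\frac12$. So the two probabilities are equal. The conditional probability of this event is strictly increasing in each neighbouring height. Under a monotone coupling the two extremal measures must therefore coincide, which proves uniqueness.

Now let $\beta>\beta_R$, and let $S\ge K$ be odd. Apply Proposition 2.7 with $U=0$ on $\{0,\dots,S\}$ and $U=\infty$ elsewhere, to the field $\xi=h-(S-1)/2$. Any limit point of the torus measures is a Gibbs measure, and it has a sea by Lemma 2.8. The symmetry $h\mapsto S-h$ exchanges high and low seas, so each has probability $\frac12$. The type of the sea is a tail event, whereas a unique Gibbs measure is tail trivial. ∎

## Appendix A. Infinite-volume states

We prove Lemma 2.1. Constants here may depend on $\lambda$ and $\theta$. The limit defining $f$ exists by supermultiplicativity, on pinning a grid of lines at height $0$.

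*(a)* Since $0$ is the lowest possible height, $\mathrm P^0_{\Lambda,\lambda,\theta}$ increases with $\Lambda$ and lies below every Gibbs measure. We have
$$e^{-\theta|\Lambda|}\le Z^0_{\Lambda,\lambda,\theta}\le(1-e^{-\lambda})^{-|\Lambda|}.$$
By FKG,
$$\prod_{x\in\Lambda}\mathrm P^0_{\Lambda,\lambda,\theta}(e^{\lambda h_x/2})\le\frac{Z^0_{\Lambda,\lambda/2,\theta}}{Z^0_{\Lambda,\lambda,\theta}}\le\Big(\frac{e^\theta}{1-e^{-\lambda/2}}\Big)^{|\Lambda|}. \tag{A.1}$$
Each factor is at least $1$ and increases with $\Lambda$. Hence the limit $\mu^-_{\lambda,\theta}$ exists, and $\mu^-_{\lambda,\theta}(e^{\lambda h_0/2})\le e^\theta/(1-e^{-\lambda/2})$.

Being the smallest Gibbs measure, it is invariant under the lattice symmetries and extremal, hence mixing. Association and monotonicity come from finite volume. Right-continuity in $\lambda$ follows by interchanging two increasing limits. The moment bound also shows that the monotone limits in $\lambda$ used in Section 2 are states.

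*(b)* Let $\Lambda=\Lambda_r$, and drop $\lambda,\theta$ from the notation. Let $G_\eta(h)$ be the energy of the edges leaving $\Lambda$, with boundary condition $\eta$. By Jensen's inequality, the relative entropy of $\mathrm P^\eta_\Lambda$ with respect to $\mathrm P^0_\Lambda$ is at most
$$\mathrm P^\eta_\Lambda(G_0-G_\eta)+\mathrm P^0_\Lambda(G_\eta-G_0)\le\mathrm P^\eta_\Lambda(G_0)+\mathrm P^0_\Lambda(G_\eta).$$
Average over $\eta\sim\nu$. Since $W(k)\le W(1)k^2$, and since $\nu$ and $\mu^-$ have finite second moments, the marginal of $\nu$ on $\Lambda$ has relative entropy $O(r)$ with respect to $\mathrm P^0_\Lambda$.

The entropy inequality now gives $\nu(F)\le\log\mathrm P^0_\Lambda(e^F)+O(r)$ for
$$F=-(\lambda'-\lambda)\sum_{x\in\Lambda}h_x-(\theta'-\theta)\sum_{x\in\Lambda}\mathbf 1\{h_x=0\}.$$
Divide by $|\Lambda|$ and let $r\to\infty$.

*(c)* Couple $\nu$ and $\mu^-$ monotonically. If their means agree, the coupled fields agree.

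For the second criterion, the conditional probability of $h_0=0$ given the neighbours is the reciprocal of
$$\sum_{k\ge0}\exp\Big\{\theta\,\mathbf 1\{k>0\}-\lambda k-\sum_{y\sim0}\big(W(h_y-k)-W(h_y)\big)\Big\}.$$
By convexity, every term is non-decreasing in $h_y$. The terms with $k>h_y$ increase strictly when $h_y$ is raised by one. So the conditional probability is strictly decreasing in each $h_y$, and equal contact probabilities force the coupled fields to agree.

*(d)* The bound (A.1) also holds on the torus, where all the factors are equal. The torus measures are therefore tight, and each of their limit points is a state. ∎
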